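\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Dropping Eight Bodies]{Dropping Eight Bodies:\\Escape to Infinity in Finite Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

\begin{abstract}
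We prove that point masses released from rest under Newtonian gravity can reach infinity in finite time without any collision. This happens for $n$ equal masses in $\R^3$, for every even $n\ge8$, and the moment of inertia can diverge arbitrarily slowly. A binary bounces between two bodies on an axis and gains energy at each near-triple collision. The remaining bodies exert a torque on the binary whose sign reverses as the binary shrinks. Its angular momentum can therefore start at zero and return to zero at the singular time without producing a collision. The proof uses the \textsc{Brouwer} degree on an explicit two-parameter family of initial configurations. It needs neither a transversality hypothesis nor numerical integration.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{$n$-body problem}
We consider $n$ bodies of equal mass with positions $q_i\in\R^3$. In suitable units, \textsc{Newton}'s equations are
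\begin{equation}\label{eq:newton}
\ddot q_i=\sum_{j\ne i}\frac{q_j-q_i}{|q_j-q_i|^3},\qquad 1\le i\le n.
\end{equation}
Let $I$ be the moment of inertia about the center of mass and $E$ the energy. The \textsc{Lagrange}--\textsc{Jacobi} identity gives
\begin{equation}\label{eq:LJ}
\ddot I\ge 2E.
\end{equation}
If a maximal solution ends at a finite time $T$, then by \textsc{von Zeipel}'s theorem \cite{vZ} either all positions converge, and there is a collision, or $I(t)\to\infty$. The second case is called a \emph{non-collision singularity}. A \emph{brake orbit} is a solution with $\dot q(0)=0$. It has negative energy and zero angular momentum, and it satisfies $q(-t)=q(t)$.

\subsection{Main results}
Dropped bodies begin by contracting. For three bodies, \textsc{Link}, \textsc{Osburg}, \textsc{Scholz} and \textsc{Quaschner} \cite{LOSQ} showed that $I$ decreases until the first collinear configuration. We ask how a free fall can end, and show that it can end in a non-collision singularity.

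\begin{theorem}\label{thm:main}
Let $n\ge8$ be even. There is a configuration of $n$ equal masses in $\R^3$ such that the solution of \eqref{eq:newton} released from rest at this configuration is collision-free on a bounded interval $(-T,T)$ and satisfies
\[
I(t)\to\infty\qquad(t\to\pm T).
\]
The two-parameter family of Definition~\ref{def:family} contains uncountably many such configurations.
\end{theorem}

The second theorem shows that there is no minimal rate of divergence in \textsc{von Zeipel}'s theorem, even among brake orbits with equal masses.

\begin{theorem}\label{thm:slow}
Let $\Psi\colon(0,\infty)\to(0,\infty)$ satisfy $\Psi(\delta)\to\infty$ as $\delta\to0$. The solution in Theorem~\ref{thm:main} can be chosen such that $I(t)\le\Psi(T-t)$ for all $t$ close to $T$.
\end{theorem}

\subsection{Related Research and Literature}
\textsc{Moeckel}, \textsc{Montgomery} and \textsc{Venturelli} \cite{MMV} studied brake orbits of three bodies up to their first syzygy, and two of their conjectures were proved in \cite{LOSQ}. See \cite{Mon} for a survey.

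\textsc{Painlev\'e} conjectured that non-collision singularities exist for $n\ge4$. \textsc{Mather} and \textsc{McGehee} \cite{MM} used repeated near-triple collisions to send four collinear bodies to infinity, allowing regularized binary collisions. Collision-free examples were given by \textsc{Xia} \cite{Xia} for five bodies in space, by \textsc{Gerver} \cite{Ger} for many bodies in the plane, and by \textsc{Xue} \cite{Xue} for four bodies in the plane. \textsc{Gerver}, \textsc{Huang} and \textsc{Xue} \cite{GHX} let a binary of two equal masses bounce between two bodies of comparable mass. They first allow binary collisions. They then remove these for a residual subset of an open set of masses, using a numerically verified transversality condition.

To our knowledge, no solution with a non-collision singularity was known to start from rest. This condition fixes half of the phase space coordinates. In particular, a binary cannot be given initial angular momentum to keep it from colliding.

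We use several ideas from these works. The bouncing binary is the mechanism of \cite{GHX}. The axial symmetry, and the use of a weak torque to let the angular momentum of a binary tend to zero without vanishing, come from \cite{Xia}. The flow at triple collision was described by \textsc{Devaney} \cite{Dev}, following \textsc{McGehee} \cite{McG}. The behavior in Proposition~\ref{prop:branches} is known from \textsc{Sim\'o} and \textsc{Mart\'inez} \cite{Simo,SM} in terms of numerically determined mass thresholds; we include a proof by hand for equal masses. Our induction starts from the isosceles case of the side ordering in \cite{LOSQ}. The new ingredients are the sign-reversing torque and a degree argument that controls the phase and the angular momentum of the binary together.

\subsection{Structure}
Section~\ref{sc:prelim} introduces the initial configurations, the regularization and the collision manifold. Theorem~\ref{thm:main} is proved in Section~\ref{sc:main} and Theorem~\ref{thm:slow} in Section~\ref{sc:slow}. Section~\ref{sc:outlook} lists what remains open.

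\section{Preliminaries}\label{sc:prelim}
\subsection{Symmetric configurations}
Write $\R^3=\mathbb C\times\R$. We consider configurations consisting of
\begin{itemize}
\item two \emph{axial bodies} at $(0,z_+)$ and $(0,z_-)$,
\item the \emph{binary} at $(\pm\zeta,z)$, with $r:=|\zeta|$,
\item the \emph{frame}, made of pairs $(\pm\xi_l,z_l)$ for $1\le l\le n/2-2$.
\end{itemize}
They are invariant under the half-turn about the vertical axis, so a brake orbit keeps this form.

\begin{definition}[Initial configurations]\label{def:family}
Let $\varepsilon>0$ be small and $\ell,D$ large; they are fixed in Proposition~\ref{prop:first}. For a parameter
\[
p=(\eta,\beta)\in\mathcal R:=[\sqrt3-\varepsilon,\sqrt3+\varepsilon]\times[3,4]
\]
we release the bodies from rest at $\zeta=1$, $z=z_l=0$, $z_+=\eta$, $z_-=-\ell$ and
\[
\xi_1^2=D^2\ee^{-\ii\pi/4+\ii\beta/D^2},\qquad
\xi_2^2=-D^2\ee^{-\ii\pi/4},\qquad
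\xi_l=lD^2\ee^{\ii\pi/8}\quad(l\ge3).
\]
\end{definition}

Thus the binary and the upper axial body form a nearly equilateral triangle, and the first four frame bodies form a large rectangle that is nearly a square.

\subsection{Regularization}
During the construction we continue solutions through collisions of the two bodies of the binary. Such collisions will be absent from the final solution. Write $\ddot\zeta=-\zeta/(4r^3)+F$ and define the \textsc{Kepler} energy, the angular momentum and the \textsc{Laplace} vector by
\begin{equation}\label{eq:hce}
h=\tfrac12|\dot\zeta|^2-\frac1{4r},\qquad c=\Im(\bar\zeta\dot\zeta),\qquad e=\frac\zeta r+4\ii c\dot\zeta.
\end{equation}
Then $c(0)=0$, $e(0)=1$ and
\begin{equation}\label{eq:variation}
\dot h=\Re(\bar F\dot\zeta),\qquad \dot c=\Im(\bar\zeta F),\qquad \dot e=4\ii(\dot c\dot\zeta+cF).
\end{equation}
In the \textsc{Levi-Civita} variables $\zeta=w^2$, $dt=r\,d\sigma$, the equations become
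\[
2w''=hw+r\bar wF,\qquad h'=2\Re(\bar Fww'),\qquad 2|w'|^2=\tfrac14+hr.
\]
They are smooth at $w=0$, and so are $c=2\Im(\bar ww')$ and $e=8w'^2-4hw^2$. Convergence of solutions always refers to these variables.

\begin{definition}
A \emph{node} is a time at which $\Re w=0$.
\end{definition}

Every binary collision is a node. If $\Re w=\Re w'=0$, then $e=-1$. Hence nodes are simple zeros of $\Re w$ as long as $\Re e>0$. At a node with $r>0$ we have $\zeta=-r$, so
\begin{equation}\label{eq:node}
|e+1|=4|c\dot\zeta|.
\end{equation}

\subsection{Triples and scaling}
Consider the binary together with one axial body. Let $y=z_+-z$ or $y=z-z_-$, respectively, and $R=\sqrt{r^2+y^2}$. Then
\begin{equation}\label{eq:triple}
\ddot\zeta=-\frac{\zeta}{4r^3}-\frac{\zeta}{R^3}+f,\qquad \ddot y=-\frac{3y}{R^3}+g,
\end{equation}
where $f$ and $g$ come from the other bodies. The energy of the triple satisfies
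\begin{equation}\label{eq:H}
H=|\dot\zeta|^2+\frac{\dot y^2}3-\frac1{2r}-\frac2R,\qquad \dot H=2\Re(\bar f\dot\zeta)+\tfrac23g\dot y.
\end{equation}
\emph{Rescaling by} $\rho\in(0,1]$ means dividing lengths by $\rho$ and times by $\rho^{3/2}$. This preserves \eqref{eq:newton} and $e$, multiplies $h$ and $H$ by $\rho$, and divides $c$ by $\sqrt\rho$. Bounds $|f|\le\kappa r$ and $|g|\le\kappa$ remain valid with $\rho^2\kappa$ in place of $\kappa$.

\subsection{The collision manifold}
Suppose $f=g=0$ and $c=H=0$. Then $e$ is constant and $\zeta=re$. Put
\[
r=\frac{\varrho\cos s}{\sqrt2},\qquad y=\sqrt{\tfrac32}\,\varrho\sin s,\qquad v=\sqrt\varrho\,\dot\varrho,\qquad dt=\varrho^{3/2}d\tau,\qquad u=\frac{ds}{d\tau}.
\]
The angle $s\in[-\pi/2,\pi/2]$ is reflected at the binary collisions $s=\pm\pi/2$, and
\begin{equation}\label{eq:mcgehee}
u^2+v^2=V(s):=\frac{\sqrt2}{\cos s}+\frac4{\sqrt{1/2+\sin^2s}},\qquad \frac{dv}{d\tau}=\frac{u^2}2,\qquad \frac{du}{d\tau}=\frac{V'(s)-uv}2.
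\end{equation}
We have $V\ge6$, with equality only at the equilateral shapes $s=\pm\pi/4$. Hence $s$ reverses direction only at binary collisions as long as $|v|<\sqrt6$, and
\begin{equation}\label{eq:dv}
dv=\tfrac12\sqrt{V-v^2}\,|ds|.
\end{equation}

\begin{lemma}[\textsc{Devaney} \cite{Dev}]\label{lem:devaney}
After regularization of binary collisions, \eqref{eq:mcgehee} defines a flow on a surface on which $v$ is proper. The function $v$ increases strictly along every nonconstant orbit. There are six rest points: two with $s=0$, $v^2=5\sqrt2$, and four saddles with $s=\pm\pi/4$, $v^2=6$.
\end{lemma}

Let $\Gamma_+$ and $\Gamma_-$ be the unstable branches of the saddle $(s,v)=(\pi/4,-\sqrt6)$ along which $s$ initially increases and decreases, respectively.

\section{Proof of Theorem \ref{thm:main}}\label{sc:main}
We first compute the torque exerted by the frame (Section~\ref{ss:torque}). We then show that a suitable near-triple collision throws the binary back at high speed, with a much smaller size (Sections~\ref{ss:branches}--\ref{ss:flight}). The closer the encounter, the more often the binary oscillates on its way to the other axial body. A degree argument turns this into a new triple collision there, and the step can be repeated (Sections~\ref{ss:windows} and~\ref{ss:step}).

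\subsection{The torque equation}\label{ss:torque}

\begin{lemma}\label{lem:torque}
Let $D$ be large and $S=D^2+z^2+r^2$. As long as $t\le3$ and $r\le2$, the following holds uniformly in $z$ and $z_\pm$. The frame contributes $O(D^{-2})$ to the accelerations of the four other bodies and $O(r/D^3)$ to $F$. Moreover,
\begin{equation}\label{eq:torque}
\dot c=\frac3{S^{5/2}}\Bigl(\beta\Im(\ee^{\ii\pi/4}\bar\zeta^2)-\frac{35}{12}\frac{D^4}{S^2}\Re\zeta^4+O(r^2/D)\Bigr)+\sum_{l\ge3}\theta_l,
\end{equation}
where $\theta_l=O(r^2/D^6)$, and
\begin{equation}\label{eq:positive}
\dot c>0\qquad\text{if }\ 0<r\le\tfrac12\ \text{ and }\ |\Im\zeta|\le r/10.
\end{equation}
\end{lemma}

\begin{proof}
While the frame bodies stay within distance $1$ of their initial positions, each is at distance at least $D/2$ from all other bodies. Hence they move by only $O(D^{-2})$. The horizontal field of the frame is odd in $\zeta$ and has derivative $O(D^{-3})$. This proves the first assertion.

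The axial bodies exert no torque. Put $b=\Re(\bar\zeta\xi_l)$, $W_l=\bar\zeta^2\xi_l^2$ and $S_l=r^2+|\xi_l|^2+(z-z_l)^2$. The $l$-th pair contributes
\[
\theta_l=\Im(\bar\zeta\xi_l)\bigl((S_l-2b)^{-3/2}-(S_l+2b)^{-3/2}\bigr)
=\frac{3\Im W_l}{S_l^{5/2}}\Bigl(1+\frac{35}{12}\frac{|W_l|+\Re W_l}{S_l^2}+O\Bigl(\frac{b^4}{S_l^4}\Bigr)\Bigr).
\]
For $l\ge3$ this is $O(r^2/D^6)$. For $l=1,2$ we have
\[
S_l=S\bigl(1+O(D^{-3})\bigr),\qquad |\xi_l|^2=D^2+O(D^{-1}),\qquad \xi_l^4=-\ii D^4+O(D^2),
\]
and $\xi_1^2+\xi_2^2=\beta\ee^{\ii\pi/4}+O(D^{-1})$. Adding $\theta_1$ and $\theta_2$ and using $2\Im W_l\Re W_l=\Im W_l^2$ gives \eqref{eq:torque}.

Under the assumptions of \eqref{eq:positive}, we have $\Im(\ee^{\ii\pi/4}\bar\zeta^2)\ge r^2/2$. The bracket in \eqref{eq:torque} is then at least $r^2(\frac32-\frac{35}{48}-O(D^{-1}))>0$. For $l\ge3$ we have $\Im W_l>0$, so $\theta_l>0$.
\end{proof}

For $\zeta$ and $z$ near their initial values, the quartic term dominates and $\dot c<0$. The binary thus acquires negative angular momentum while it is large, and loses it again once it is small.

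\subsection{The two unstable branches}\label{ss:branches}

\begin{lemma}\label{lem:sign}
The branch $\Gamma_-$ runs monotonically in $s$ to $s=-\pi/2$ and arrives there with $v<0$.
\end{lemma}

\begin{proof}
As a function of $\gamma=\cos2s$, we have $V=2(1+\gamma)^{-1/2}+4(1-\gamma/2)^{-1/2}=6+\frac98\gamma^2+\dots$. Its fourth derivative is positive, so $(V-6)/\gamma^2$ is convex on $[0,1]$. The endpoint values are $9/8$ and $5\sqrt2-6<9/8$. Therefore
\begin{equation}\label{eq:majorant}
V(s)\le6+\tfrac98\cos^22s\qquad(|s|\le\pi/4).
\end{equation}
Put $a=-v$, so that $da/ds=\frac12\sqrt{V-a^2}$ on the first leg of $\Gamma_-$. Let $B(s)$ be positive and increasing, with
\begin{equation}\label{eq:barrier}
4B'^2+B^2>V.
\end{equation}
Where $a=B$ we have $a'<B'$, so the inequality $a>B$ persists as $s$ decreases. We use three such barriers. All decimals in their definitions are exact.

\emph{Step 1: $0\le s<\pi/4$.} Put $X=(\pi/4-s)^2<0.62$ and
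\[
B_1=\sqrt6-0.71X+0.165X^2-0.03X^3.
\]
The unstable eigenvalue of the saddle is $\lambda=(\sqrt6+\sqrt{78})/4<2.84$, and $a=\sqrt6-\lambda X/4+o(X)$. Hence $a>B_1$ for small $X$. By \eqref{eq:majorant} and \textsc{Taylor}'s formula,
\[
V\le6+\tfrac92X-6X^2+\tfrac{16}5X^3-\tfrac{32}{35}X^4+\tfrac{256}{1575}X^5.
\]
Expanding the squares gives
\[
4B_1'^2+B_1^2-V\ge X\bigl(0.087-0.186X+0.205X^2\bigr)+X^4(0.033-0.043X)>0,
\]
since the quadratic has negative discriminant. Thus $a(0)>B_1(0)>2.067$.

\emph{Step 2: $-\pi/4\le s\le0$.} Put $b=-s$ and $B_2=2.067-0.89b-0.1b^2$. Then
\[
4B_2'^2+B_2^2\ge7.44-2.256b+0.538b^2+0.178b^3.
\]
The right side of \eqref{eq:majorant} is concave for $b\le\pi/8$ and convex for $b\ge\pi/8$. Its tangent at $\pi/12$ gives $V\le7.354-1.948b$ on the first range. Its chord gives $V\le7.125-1.432b$ on the second. So $4B_2'^2+B_2^2-V$ is bounded below by
\[
0.086-0.308b+0.538b^2\qquad\text{and}\qquad0.315-0.824b+0.607b^2,
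\]
respectively. Both have negative discriminant. Thus $a(-\pi/4)>B_2(-\pi/4)>1.306$.

\emph{Step 3: $-\pi/2<s\le-\pi/4$.} Put $d=s+\pi/2<0.786$ and
\[
B_3=0.004+\sqrt d\,(1.2+0.42d-0.1d^2).
\]
Then $B_3(-\pi/4)<1.306$. The power series of $d/\sin d$ has nonnegative coefficients, and evaluation at $\pi/4$ gives $d/\sin d\le1+0.18d^2$. Convexity in $\sin^2d$ gives $4(\frac32-\sin^2d)^{-1/2}\le3.266+1.47d^2$. Hence
\begin{align*}
Vd&\le1.415+3.266d+0.255d^2+1.47d^3,\\
(4B_3'^2+B_3^2)\,d&\ge1.44+3.024d+1.827d^2-0.252d^3+0.12d^4.
\end{align*}
The difference of the right sides is $0.025-0.242d+1.572d^2-1.722d^3+0.12d^4$. For $d\le1/2$ it is at least $0.025-0.242d+0.711d^2>0$. On $[0.5,0.786]$ it is concave and exceeds $0.01$ at both endpoints. So \eqref{eq:barrier} holds, and $a(-\pi/2)\ge0.004$.
\end{proof}

\begin{proposition}\label{prop:branches}
\leavevmode
\begin{enumerate}
\item $\Gamma_+$ has exactly one binary collision before it first reaches $y=0$, and $\Gamma_-$ has none. Both cross $y=0$ transversally, with $r>0$.
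\item A solution on $\Gamma_-$ exists for all later times, and $\dot y\to3\nu$, $h\to-\frac32\nu^2$ for some $\nu>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $\Gamma_-$ this follows from Lemma~\ref{lem:sign}. For $s=\pi/2-d\ge\pi/4$ we have $V\le1.58/d+4$. Substituting $d=x^2$ and applying the \textsc{Cauchy}--\textsc{Schwarz} inequality gives
\[
\int_{\pi/4}^{\pi/2}\tfrac12\sqrt V\,ds\le\sqrt{\tfrac\pi4\bigl(1.58+\tfrac\pi3\bigr)}<1.44.
\]
By \eqref{eq:majorant}, the integral over $[0,\pi/4]$ is less than $1.05$. Along the route $\pi/4\to\pi/2\to0$, the function $v$ therefore gains less than $3.93<2\sqrt6$. So $|v|<\sqrt6$, and $\Gamma_+$ follows this route.

(2) After its collision at $s=-\pi/2$, the branch $\Gamma_-$ solves $dv/ds=\frac12\sqrt{V-v^2}$ with negative initial value. The function $a(s)$ from Lemma~\ref{lem:sign} solves the same equation with positive initial value. By time reversal, its graph is part of the stable branch that reaches the saddle $(\pi/4,\sqrt6)$ from $s<\pi/4$. Thus $\Gamma_-$ stays below this graph, does not converge to that saddle, and crosses $s=\pi/4$ with $v<\sqrt6$.

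While $v<\sqrt6$, write $v=-\sqrt6\cos\psi$ with $\psi\in(0,\pi)$. By \eqref{eq:dv}, $d\psi\ge|ds|/2$, strictly for $s\ne\pm\pi/4$. The route $\pi/4\to-\pi/2\to\pi/2\to\pi/4$ has length $2\pi$. Hence $v$ passes $\sqrt6$ at a point with $s>\pi/4$. Afterwards $s$ cannot return to $\pi/4$, since $v^2\le V$. There are no rest points with $s>\pi/4$, so $v\to\infty$. In particular, $\varrho$ is eventually increasing and there is no triple collision.

Now $v\sqrt\varrho=2r\dot r+\frac23y\dot y$, and $H=0$ gives $|r\dot r|\le\sqrt{5r/2}$. Hence $\sqrt y\,\dot y\to\infty$. The quantity $\dot y^2-6/y$ becomes positive, and it is nondecreasing while $y,\dot y>0$. Since $\ddot y<0$, the velocity $\dot y$ has a positive limit $3\nu$. The limit of $h$ follows from $H=0$.
\end{proof}

\subsection{Approach to an axial body}

\begin{definition}\label{def:approach}
Let $\Lambda\ge1$ and $0\le\kappa\le1/(4\Lambda^3)$. An \emph{approach} is a regularized solution of \eqref{eq:triple} which at some time $t_*$ satisfies
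\[
0<y\le\Lambda,\qquad r\le\Lambda,\qquad|H|\le\Lambda,\qquad\Lambda^{-1}\le-\dot y\le\Lambda,
\]
and for which $|f|\le\kappa r$ and $|g|\le\kappa$ from then on, as long as $y>0$.
\end{definition}

\begin{lemma}\label{lem:approach}
Along an approach, $y$ decreases to $0$ at a finite time $t_a$, and $r,c$ have limits $r_a,c_a$ there. With constants $C$ depending only on $\Lambda$, we have on $[t_*,t_a)$
\begin{equation}\label{eq:apriori}
\dot y\le-\frac1{2\Lambda},\qquad r+|H|+r|\dot\zeta|^2\le C,\qquad\dot y^2+|h|\le\frac CR.
\end{equation}
In particular, $r_a=0$ implies $c_a=0$. If $|c_a|\le r_a^2$, then also
\begin{equation}\label{eq:narrow}
|c|\le CR^{4/3},\qquad|e(t)-e(t_*)|\le C\bigl(\kappa+|c_a|r_a^{-3/2}\bigr),
\end{equation}
where the last term is omitted if $r_a=0$.
\end{lemma}

\begin{proof}
While $y>0>\dot y$, we have
\[
-2\kappa|\dot y|\le\frac{d}{dt}\dot y^2\le\Bigl(\frac6{y^2}+2\kappa\Bigr)|\dot y|.
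\]
Integration gives $1/(2\Lambda^2)\le\dot y^2\le C+6/y$. So the approach lasts a bounded time, and $\int|\dot y|\,dt\le\Lambda$.

By \eqref{eq:H}, $r|\dot\zeta|^2\le rH+5/2$. Thus $\mathcal E=1+r^2+|H|$ satisfies $|\dot{\mathcal E}|\le C\mathcal E+|\dot y|$ and is bounded. Next, \eqref{eq:H} gives $\dot y^2\le C/r$. Together with $\dot y^2\le C/y$ and $2h=H+2/R-\dot y^2/3$, this proves \eqref{eq:apriori}. These bounds show that the regularized solution exists until $y$ reaches $0$. They also show that $r^{3/2}$ is \textsc{Lipschitz} and that $|c|\le C\sqrt r$. Since $|\dot c|\le\kappa r^2$, the limits exist.

Put $\delta=t_a-t\le2\Lambda y(t)$. On $[t,t_a]$ we have $r\le C(r(t)+\delta^{2/3})$. Hence $r_a^2\le CR(t)^{4/3}$ and
\[
|c(t)-c_a|\le C\kappa\delta\bigl(r(t)^2+\delta^{4/3}\bigr)\le C\kappa R(t)^2.
\]
This gives the first bound in \eqref{eq:narrow}. By \eqref{eq:variation} it also gives $|\dot e|\le C\kappa+4|c_a|/R^2$. If $r_a>0$, we use $R\ge r_a/2$ for $\delta\le r_a^{3/2}/C$ and $R\ge\delta/(2\Lambda)$ otherwise. This yields $\int R^{-2}dt\le Cr_a^{-3/2}$ and proves the second bound.
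\end{proof}

We call $t_a$ the \emph{arrival}, and we call it \emph{narrow} if $|c_a|\le r_a^2$. Rescaling preserves narrowness. The arrival is a triple collision exactly if $r_a=0$.

\begin{remark}\label{rem:continuity}
Suppose that approaches with common $t_*$ and $\Lambda$ converge to an approach on compact subintervals of its domain $[t_*,t_a)$. Then $t_a$, $r_a$ and $c_a$ converge as well, even if the limit ends in a triple collision. Indeed, $t_a-t\le2\Lambda y(t)$, and $r^{3/2}$ and $c$ are uniformly \textsc{Lipschitz}.
\end{remark}

\subsection{Passage near triple collision}

\begin{proposition}\label{prop:near}
Consider narrow approaches with common $t_*$ and $\Lambda$, along which $|e-1|\le1/20$.
\begin{enumerate}
\item If such an approach ends in a triple collision, then $y/r\to\sqrt3$ and it has finitely many nodes.
\end{enumerate}
Let a sequence of such approaches converge to one that ends in a triple collision. Fix a time $t'<t_a$ after all nodes of the limit, and call a node \emph{late} if it lies between $t'$ and the arrival.
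\begin{enumerate}\setcounter{enumi}{1}
\item All but finitely many members have either no late node, or exactly one late node and $r_a>0$.
\item If the members have no late node and $r_a>0$, then their states at arrival, rescaled by $r_a$, are bounded. Every limit point is the first crossing of $y=0$ on $\Gamma_-$.
\end{enumerate}
\end{proposition}

\begin{proof}
Index the sequence by $m$, allowing it to be constant. Choose times $t^m\le t_a^m$ that converge to the collision time and satisfy $\lambda_m:=R(t^m)>0$. Then $\lambda_m\to0$. Rescale by $\lambda_m$ and move $t^m$ to time $0$. By \eqref{eq:apriori}, the rescaled states are bounded. A subsequence converges to a solution with $f=g=0$ and $H=0$, and with $c=0$ by \eqref{eq:narrow}. For this solution $\zeta=re$ with $\Re e>0$, so its nodes are exactly its binary collisions.

Throughout its past we have $y\ge0$, $\dot y\le0$ and $\dot y^2\le C/R$. Hence $v$ is bounded there. By Lemma~\ref{lem:devaney}, the solution tends to a rest point in backward time.

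Suppose this rest point has $s=0$. Since $\frac d{dt}\varrho^{3/2}=\frac32v$, we obtain $R^3\sim\frac{45}8(t-\bar t)^2$. Here either $t\to-\infty$ and $\bar t=0$, or $t$ decreases to a triple collision time $\bar t$. So there is a compact interval of negative times on which
\[
\frac3{R^3}>\frac1{2(t-\bar t)^2}
\]
and on which $|t-\bar t|$ changes by a factor larger than $\ee^{2\pi}$. On this interval the rescaled solutions satisfy $y_m\ge\sqrt{\lambda_m}/C$ by \eqref{eq:apriori}, while $|g_m|\le\lambda_m^2$. Thus $\ddot y_m=-(3R^{-3}+o(1))y_m$. By \textsc{Sturm} comparison with the equation $\ddot y=-y/(2(t-\bar t)^2)$, the function $y_m$ has a zero there, a contradiction.

The rest point is therefore $(\pi/4,-\sqrt6)$, the sign of $v$ being fixed by $\dot y\le0$. The limit state is either this rest point, or it lies on $\Gamma_\pm$ no later than the first crossing of $y=0$. In the second case, Proposition~\ref{prop:branches}(1) and continuous dependence give $r_a^m>0$ for large $m$.

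(1) For a constant sequence the second case is impossible. Hence every limit state is the rest point. So $y/r\to\sqrt3$, and nodes do not accumulate at $t_a$. Being simple, they do not accumulate elsewhere.

(2) Let $t^m$ be the first late node. The limit state is a binary collision, so it is the first one on $\Gamma_+$. By Proposition~\ref{prop:branches}(1), for large $m$ the arrival follows without a further node, and $r_a^m>0$.

(3) Let $t^m=t_a^m$. The limit state is the first crossing on $\Gamma_+$ or on $\Gamma_-$. On $\Gamma_+$ this crossing is preceded by a simple node, which would give a late node for large $m$.
\end{proof}

\subsection{Flight to the other axial body}\label{ss:flight}
We return to the family of Definition~\ref{def:family}. The \emph{first arrival} $t_1$ is the first time at which $z$ reaches $z_+$. If $t_j$ is not a triple collision, then $t_{j+1}$ is the next time at which $z$ reaches the height of the other axial body. We write $r_j$, $c_j$ and $L_j$ for the values of $r$, $c$ and $z_+-z_-$ at $t_j$.

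The $j$-th arrival is \emph{regular} at $p$ if, after a fixed rescaling, it ends an approach with the same $t_*$ and $\Lambda$ for all parameters near $p$, and the other axial body keeps a positive distance from the triple during this approach. By Remark~\ref{rem:continuity}, $t_j$, $r_j$ and $c_j$ are then continuous at $p$. The same holds for the positions and velocities at $t_j$ of the center of mass of the triple and of the other axial body, since their accelerations are bounded.

\begin{proposition}\label{prop:flight}
Let $p_m\to p$, where the $j$-th arrival at $p$ is a regular triple collision with $t_j<3$. Suppose that for $p_m$ this arrival is narrow, that $|e-1|\le1/20$ up to $t_j$, that there is no late node, and that $\rho:=r_j>0$. Then for large $m$ the next arrival exists and is regular. As $m\to\infty$, the following holds on $[t_j,t_{j+1})$.
\begin{enumerate}
\item $t_{j+1}-t_j\to0$, $\sup r\to0$ and $|c_{j+1}-c_j|/\rho^2\to0$.
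\item $L_{j+1}\ge2L_j$, and $z,z_\pm$ change by at most $3L_j$.
\item The number of nodes tends to infinity.
\item Along those $m$ for which $t_{j+1}$ is narrow, $\sup|e-e(t_j)|\to0$, and eventually $t_{j+1}$ is not a node unless $r_{j+1}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that the $j$-th arrival is at the upper body; the other case is symmetric. Rescale by $\rho$. By Proposition~\ref{prop:near}(3) we may pass to a subsequence along which the triple converges to the solution on $\Gamma_-$, on compact time intervals. The velocities of its center of mass and of the lower body tend to $0$.

Let $M$ be large. By Proposition~\ref{prop:branches}(2), there is a fixed rescaled time at which, for large $m$, we have $y=z_+-z\ge M$ and
\begin{equation}\label{eq:cruise}
(h,\dot z,\dot z_+,\dot z_-)\quad\text{is within $1/M$ of}\quad\bigl(-\tfrac32\nu^2,-\nu,2\nu,0\bigr).
\end{equation}
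At that time $\tilde y:=z-z_-=L_j/\rho+O(1)$.

Fix a small neighborhood of the vector on the right of \eqref{eq:cruise}, depending only on $\nu$. As long as the vector on the left stays in it and $\tilde y\ge M$, we have $r+r|\dot\zeta|\le C$, $\dot y\ge\nu$ and $\dot{\tilde y}\le-\nu/2$. This lasts for a time $O(1/\rho)$. By \eqref{eq:variation} and Lemma~\ref{lem:torque}, the derivative of the vector is bounded by $C(y^{-2}+\tilde y^{-2}+\rho^2)$, with $C$ independent of $M$. Its total change is therefore at most $C/M+O(\rho)$. We fix $M$ so large that the vector stays in the neighborhood until $\tilde y=M$.

At that moment the binary and the lower body begin an approach, with $\Lambda$ independent of $m$ and $\kappa=O(\rho^2)$. After enlarging $\Lambda$, this also holds for nearby parameters, so the next arrival is regular. The duration of the approach and the values of $r$ on it are bounded.

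In the original units, $t_{j+1}-t_j=O(\sqrt\rho)$ and $r=O(\rho)$. In particular, Lemma~\ref{lem:torque} applies throughout. It gives $|c-c_j|=O(\rho^{5/2})$, which proves (1). By \eqref{eq:cruise}, the heights $z$, $z_+$ and $z_-$ change by $-L_j$, $2L_j$ and $0$, up to errors $O(L_j/M)+o(1)$. This proves (2) if $M$ is large enough.

We return to rescaled units. Before the new approach begins, we have $c=O(\rho^{3/2})$, $\int|F|\,dt=O(1)$ and $|\dot c\dot\zeta|=O(\rho^3)$. By \eqref{eq:variation}, $e$ changes by $o(1)$. Around the middle of the flight $F\to0$. There a subsequence converges, on arbitrarily long intervals, to a solution of $2w''=hw$ with constant $h<0$ and $\Re e>0$. Its real part is a nonzero sinusoid, which proves (3).

If $t_{j+1}$ is narrow, then $|c_a|\le\rho^{3/2}r_a^2$ in rescaled units. By \eqref{eq:narrow}, $e$ also changes by $o(1)$ during the approach. If $r_a>0$, then $|c\dot\zeta|=O(\rho^{3/2})$ at the arrival by \eqref{eq:apriori}, and \eqref{eq:node} shows that it is not a node.
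\end{proof}

\subsection{Windows}\label{ss:windows}
Let $N_j(p)$ be the number of nodes in $[0,t_j)$. The following definition is our induction hypothesis.

\begin{definition}
A \emph{window of order $j$} is an open set $\Omega\subset\mathcal R$ together with an integer $k\ge0$, where $k=0$ if $j=1$, with the following properties.
\begin{enumerate}
\item[(W1)] For $p\in\overline\Omega$ there are regular arrivals $t_1<\dots<t_j<3$. We have $r<2$ up to $t_1$ and $r\le1/2$ from $t_1$ to $t_j$. If $j\ge2$, there is no binary collision in $[0,t_1]$.
\item[(W2)] Put $\mathcal N=\{p\in\overline\Omega:|c_j|\le r_j^2\}$. For $p\in\mathcal N$ we have $|e-1|\le(1-2^{-j})/20$ on $[0,t_j)$, and $t_j$ is not a node if $r_j>0$.
\item[(W3)] There is a continuous map $G=(G_1,G_2)\colon\overline\Omega\to[-1,1]^2$ which sends $\partial\Omega$ to the boundary of the square and has $\deg(G,\Omega,0)\ne0$. It satisfies:
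\begin{itemize}
\item $\pm c_j>0$ where $G_2=\pm1$;
\item $N_j>k$ at points of $\mathcal N$ with $G_1=-1$;
\item at points of $\mathcal N$ with $G_1=1$, either $N_j<k$, or $N_j=k$ and $r_j>0$.
\end{itemize}
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:first}
For suitable $\varepsilon$, $\ell$ and $D$, the interior of $\mathcal R$ is a window of order $1$.
\end{proposition}

\begin{proof}
Let $\varepsilon\to0$ and $\ell,D\to\infty$. Uniformly in $p$, the upper triple converges on compact subintervals of $[0,\pi/\sqrt3)$ to the \textsc{Lagrange} collapse
\[
\zeta=r,\qquad y=\sqrt3\,r,\qquad\ddot r=-\frac3{8r^2}.
\]
From $t_*=1$ on it is an approach with fixed $\Lambda$ and $\kappa\to0$. By Remark~\ref{rem:continuity}, $t_1\to\pi/\sqrt3$, $r_1\to0$ and $\sup r\to1$. On $\mathcal N$ we have $|c_1|r_1^{-3/2}\le\sqrt{r_1}$, so $e\to1$ uniformly by \eqref{eq:narrow}. Also $|c\dot\zeta|\le Cr_1^{3/2}$ at $t_1$ if $r_1>0$. With \eqref{eq:node}, this proves (W1) and (W2).

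Along the collapse, $r=\cos^2\vartheta$ with $0\le\vartheta<\pi/2$, and $dt$ is proportional to $\cos^2\vartheta\,d\vartheta$. Hence $\int r^4dt=\frac{63}{80}\int r^2dt$. By \eqref{eq:torque} and dominated convergence,
\[
\frac{D^5c_1}3\to\int_0^{\pi/\sqrt3}\Bigl(\frac\beta{\sqrt2}r^2-\frac{35}{12}r^4\Bigr)dt=\Bigl(\frac\beta{\sqrt2}-\frac{147}{64}\Bigr)\int_0^{\pi/\sqrt3}r^2dt.
\]
This is negative for $\beta=3$ and positive for $\beta=4$. Fix $\varepsilon$ so small that these conclusions hold for all large $\ell$ and $D$.

Now consider the isolated triple with $\eta=\sqrt3\pm\varepsilon$. While $r,y>0$, the function $Y=r\dot y-y\dot r$ satisfies
\[
\frac d{dt}\frac yr=\frac Y{r^2},\qquad\dot Y=ry\Bigl(\frac1{4r^3}-\frac2{R^3}\Bigr),\qquad Y(0)=0.
\]
The sign of $\dot Y$ is that of $y/r-\sqrt3$. So $y/r$ moves monotonically away from $\sqrt3$, as in \cite{LOSQ}. By Proposition~\ref{prop:near}(1), this phase does not end in a triple collision. For $\eta=\sqrt3-\varepsilon$ it ends with $y=0<r$, so $N_1=0$ and $r_1>0$. For $\eta=\sqrt3+\varepsilon$ it ends with $r=0<y$, which is a simple node. Both conclusions persist for large $\ell$ and $D$. Thus (W3) holds with $G=((\sqrt3-\eta)/\varepsilon,\,2\beta-7)$.
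\end{proof}

\begin{lemma}[Exclusion of binary collisions]\label{lem:nocollision}
Let $\Omega$ be a window of order $j\ge2$. If $p\in\overline\Omega$ and $c_j=0$, then there is no binary collision in $[0,t_j)$.
\end{lemma}

\begin{proof}
By (W1) it suffices to consider $[t_1,t_j)$. There $r\le1/2$ and $|e-1|\le1/20$, and $r|\dot\zeta|$ is bounded. If $|\Im\zeta|>r/10$, then \eqref{eq:hce} gives $4|c\dot\zeta|\ge1/20$. Hence $r\le C|c|$, and so $|\dot c|\le Cc^2$. Otherwise $\dot c\ge0$ by \eqref{eq:positive}. Therefore
\[
\dot c\ge-Cc^2,\qquad\text{and}\qquad\dot c>0\ \text{ whenever }c=0<r.
\]
At a binary collision $c=0$. Afterwards $c$ is nonnegative and does not vanish identically. Once $c$ is positive, $1/c$ grows at most linearly. This contradicts $c_j=0$.
\end{proof}

\subsection{The induction step}\label{ss:step}

\begin{proposition}\label{prop:step}
Let $(\Omega,k)$ be a window of order $j$ and let $\delta>0$. There are two windows of order $j+1$ whose closures are disjoint and contained in $\Omega$. On these closures, $t_{j+1}-t_j\le\delta$ and Proposition~\ref{prop:flight}(2) holds. If $j\ge2$, there is no binary collision in $[0,t_{j-1}]$.
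\end{proposition}

\begin{proof}
\emph{Step 1: a map that detects triple collisions.} Put $Z=\{p\in\overline\Omega:r_j=0\}\subset\mathcal N$. By (W2) and the simplicity of nodes, $N_j$ is finite and locally constant on $\mathcal N\setminus Z$. Let $p\in Z$. By Proposition~\ref{prop:near}, nearby points of $\mathcal N$ have $N_j\in\{N_j(p),N_j(p)+1\}$, and nearby points of $Z$ have $N_j=N_j(p)$.

It follows that $N_j$ is bounded on $\mathcal N$, and that $Z_k=\{p\in Z:N_j=k\}$ and $Z\setminus Z_k$ are compact. Moreover, whether $N_j\le k$ holds is locally constant on $\mathcal N\setminus Z_k$. By (W3), $Z_k\subset\Omega$.

Choose a continuous $\chi\ge0$ on $\overline\Omega$ which vanishes near $Z_k$ and is positive on $Z\setminus Z_k$. On $\mathcal N$ define
\[
\varphi=\begin{cases}r_j+\chi&\text{if }N_j\le k,\\-(r_j+\chi)&\text{if }N_j>k.\end{cases}
\]
This function is continuous and vanishes exactly on $Z_k$. By \textsc{Tietze}'s theorem and truncation, it extends continuously to $\overline\Omega$ with $|\varphi|\le r_j+\chi$. The zero set of $\Phi=(\varphi,c_j)$ is $Z_k$.

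At a point of $\partial\Omega$ with $c_j=0$ we have $G_1=\pm1$, and $\varphi$ has the same sign. So the linear homotopy from $\Phi$ to $(G_1,c_j)$ has no zero on $\partial\Omega$. At a point of $\partial\Omega$ with $G_1=0$ we have $G_2=\pm1$, and $c_j$ has the same sign. So the linear homotopy from $(G_1,c_j)$ to $G$ has none either. Therefore
\[
\deg(\Phi,\Omega,0)\ne0.
\]

\emph{Step 2: the new window.} Choose an open neighborhood $\mathcal O$ of $Z_k$ with $\overline{\mathcal O}\subset\Omega$ and $\chi=0$ on $\overline{\mathcal O}$. If $j\ge2$, Lemma~\ref{lem:nocollision} and continuous dependence let us choose it so that no parameter in $\overline{\mathcal O}$ has a binary collision in $[0,t_{j-1}]$. For $0<\rho_-<\rho_+$ put
\[
\Pi=\{(\rho,c):\rho_-\le\rho\le\rho_+,\ |c|\le\rho^2\},\qquad\Omega'=\mathcal O\cap\Phi^{-1}(\operatorname{int}\Pi).
\]
For small $\rho_+$, the set $\Pi$ lies in a disk about $0$ that misses $\Phi(\partial\mathcal O)$. Then $\Phi(\partial\Omega')\subset\partial\Pi$, and by excision $\Phi$ has nonzero degree on $\Omega'$ over the interior of $\Pi$.

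Let $p\in\overline{\mathcal O}$ satisfy $0<\varphi\le\rho_+$ and $|c_j|\le\varphi^2$. Since $|\varphi|\le r_j$, we have $p\in\mathcal N$. Hence $r_j=\varphi$ and $N_j\le k$. Any sequence of such points with $\varphi\to0$ has a subsequence that converges to a point of $Z_k$, and its members eventually have no late node. So Proposition~\ref{prop:flight} applies.

We can therefore fix $\rho_+$ so small that all these points satisfy (W1) and (W2) of order $j+1$, as well as Proposition~\ref{prop:flight}(2) and
\begin{equation}\label{eq:cdrift}
t_{j+1}-t_j\le\delta,\qquad|c_{j+1}-c_j|<\varphi^2.
\end{equation}

\emph{Step 3: property} (W3). Among these points, those with $\varphi=\rho_+$ and narrow arrival $t_{j+1}$ form a compact set. As in Step 1, $N_{j+1}$ is bounded on it. Let $k'$ exceed this bound. By Proposition~\ref{prop:flight}(3), we can choose $\rho_-$ so small that $N_{j+1}>k'$ where $\varphi=\rho_-$. Define
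\[
G'=\Bigl(\frac{2\varphi-\rho_+-\rho_-}{\rho_+-\rho_-},\ \frac{c_j}{\varphi^2}\Bigr)\qquad\text{on }\overline{\Omega'}.
\]
This is $\Phi$ followed by a homeomorphism from $\Pi$ onto the square, so its degree is nonzero. By \eqref{eq:cdrift}, $\pm c_{j+1}>0$ where $G_2'=\pm1$. Thus $(\Omega',k')$ is a window of order $j+1$.

Repeating the construction with a new $\rho_+$ below the present $\rho_-$ gives the second window.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:first} and~\ref{prop:step} give windows $\Omega_j$ of every order $j$, with $\overline{\Omega_{j+1}}\subset\Omega_j$. They are nonempty because the degrees are nonzero. Choose $p\in\bigcap_j\overline{\Omega_j}$.

The arrivals $t_j$ increase to a limit $T\le3$. For every $j\ge2$, the regularized solution has no binary collision in $[0,t_{j-1}]$. It is therefore a collision-free solution of \eqref{eq:newton} on $[0,T)$, and it starts from rest.

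Since $L_j\ge2^{j-1}L_1$, the moment of inertia is unbounded on $[0,T)$. By \eqref{eq:LJ}, $I-Et^2$ is convex, so $I(t)\to\infty$ as $t\to T$. The statement for negative times follows from $q(-t)=q(t)$.

At each step there are two choices with disjoint closures. Different sequences of choices give different parameters, so there are uncountably many.
\end{proof}

\section{Proof of Theorem \ref{thm:slow}}\label{sc:slow}
The distance covered in a flight is bounded before its duration is chosen.

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Suppose $\Omega_j$ has been constructed. The positions at time $t_j$ are bounded on $\overline{\Omega_j}$. During the next flight the frame stays bounded, $r\le1/2$, and the heights change by at most $3L_j$. Hence $I\le M_j$ on $[t_j,t_{j+1}]$, where $M_j$ depends only on $\Omega_j$.

Set $\delta_0=1$ and choose $0<\delta_j\le\delta_{j-1}/2$ such that $\Psi\ge M_j$ on $(0,2\delta_j]$. Apply Proposition~\ref{prop:step} with $\delta=\delta_j$. For the resulting solution and $t\in[t_j,t_{j+1}]$, we have
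\[
T-t\le\sum_{i\ge j}\delta_i\le2\delta_j,
\]
and therefore $I(t)\le M_j\le\Psi(T-t)$.
\end{proof}

\section{Outlook}\label{sc:outlook}

\subsection{Fewer bodies and odd $n$}
We do not know the smallest number of bodies for which Theorem~\ref{thm:main} holds. By \textsc{Painlev\'e}'s theorem it is at least four. Our frame needs two pairs, because the torque of a single pair has the sign of $\Im(\bar\zeta^2\xi_1^2)$ regardless of the size of the binary. For odd $n$, the symmetry forces an odd number of bodies onto the axis. \textsc{Xia}'s arrangement of two binaries and one axial body, surrounded by our frame, is a natural candidate for odd $n\ge7$. We have not treated it.

\subsection{The planar problem}
The axial symmetry aims the binary exactly at its next target while allowing it to have angular momentum. In the plane, the corresponding reflection symmetry forces binary collisions. Our method therefore does not decide whether a planar brake orbit can have a non-collision singularity.

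\subsection{Improbability}
Non-collision singularities have measure zero in phase space for four bodies \cite{Saari}, and for certain classes of orbits of more bodies \cite{Qua}. The states at rest form a null set themselves, so these results do not apply to them. Theorem~\ref{thm:main} shows that the configurations whose free fall ends in a non-collision singularity form a nonempty set. We expect it to have measure zero in configuration space, but we do not prove this.

\end{document}
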